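# Barycentric cuts of convex bodies: prescribed at the centroid, almost linearly many at some point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang, Xiong and Yang constructed, for every $n\ge3$, a convex body in $\mathbb R^n$ whose centroid is the centroid of exactly one hyperplane section. We show that every nonempty finite set of hyperplanes through the centroid occurs in this way, arbitrarily close to any centrally symmetric body. In the opposite direction, every convex body in $\mathbb R^n$ has a point that is the centroid of at least a constant times $n/\log^3n$ sections. The best previous bound valid in all large dimensions was five. We also prove that seven sections can always be found when $n\ge5$. This settles Grünbaum's conjecture in dimensions five and six.

## 1. Introduction

Let $K\subset\mathbb R^n$ be a convex body with centroid $c(K)$. For $p\in\operatorname{int}K$, let $\mathcal B_K(p)$ be the set of hyperplanes $H$ such that $p$ is the centroid of $K\cap H$. Grünbaum [Gr] asked whether $|\mathcal B_K(p)|\ge n+1$ for $p=c(K)$, or at least for some $p$. The second statement is known as *Grünbaum's conjecture*.

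### Previous results

At the centroid the answer is negative. Myroshnychenko, Tatarko and Yaskin [MTY] found bodies with $|\mathcal B_K(c(K))|=1$ for $n\ge5$. Wang, Xiong and Yang [WXY] did so for all $n\ge3$ by perturbing the ball.

Patáková, Tancer and Wagner [PTW] found a gap in Grünbaum's claimed proof of the conjecture. They showed that, for $n\ge3$, some $p$ has $|\mathcal B_K(p)|\ge4$. Jiao and Zhu [JZ] improved four to five, which proves the conjecture for $n\le4$.

Karasev [K1, K2] obtained $n/2+1$ sections when $n=2^l-2$, and a bound of order $n/(m+1)$ when $n=2^l-2-m$; see also Blagojević–Karasev [BK]. These bounds come from the Stiefel–Whitney classes of $\mathbb RP^n$ and give nothing when $n=2^l-1$. The best bound valid for all large $n$ was five.

### New results

All logarithms are to base 2. Our first theorem contains the construction of [WXY] as the case where $L$ is a ball and $|\mathcal H|=1$.

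**Theorem 1.** *Let $n\ge3$. Let $L\subset\mathbb R^n$ be an origin-symmetric, smooth, positively curved convex body, and let $\mathcal H$ be any nonempty finite set of hyperplanes through the origin. There are smooth, positively curved convex bodies $K$, arbitrarily $C^\infty$-close to $L$, with $c(K)=0$ and $\mathcal B_K(0)=\mathcal H$.*

Our main result gives Grünbaum's conjecture up to a polylogarithmic factor, with no assumption on the body or the dimension.

**Theorem 2.** *Every convex body $K\subset\mathbb R^n$, $n\ge2$, has an interior point $p$ with*
$$|\mathcal B_K(p)|>\frac{n-1}{2+32\log^3n}.$$

This is an asymptotic result, and its constants are not optimized. A different argument improves the bound of [JZ] in every dimension $n\ge5$.

**Theorem 3.** *Every convex body $K\subset\mathbb R^n$, $n\ge5$, has an interior point $p$ with $|\mathcal B_K(p)|\ge7$. In particular, Grünbaum's conjecture holds for $n=5$ and $n=6$.*

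We do not settle the conjecture for $n\ge7$. Theorem 2 follows from a purely topological statement.

**Theorem 4.** *Let $N\ge1$ and $c\ge0$ be integers. Every continuous map $f:\mathbb RP^N\to\mathbb R^{N+c}$ has a fibre with more than*
$$\frac{N}{2c+32\log^3(N+1)}$$
*points.*

To obtain Theorem 2, fix $o\in\operatorname{int}K$ and apply Theorem 4 to the continuous map $\mathbb RP^{n-1}\to\mathbb R^n$ that sends a hyperplane through $o$ to the centroid of its section. This reduction appears in [BK]. In the same way, a strictly convex body has that many affine diameters with a common midpoint.

Theorem 4 is sharp up to an absolute constant for $\log^3(N+1)\le c\le N$, because a generic smooth map has at most $N/c+1$ points in each fibre. Karasev [K2] asked for a linear lower bound for maps $\mathbb RP^N\to S^N$. The case $c=1$ gives one up to the factor $\log^3N$.

Sections 2 and 3 prove Theorem 4. Sections 4 and 5 prove Theorems 3 and 1.

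## 2. Reduction to a Borsuk–Ulam theorem

Fix integers $k,r\ge1$ and $e\ge0$. Let $G=\mathbb F_2^{k+1}$, with coordinates $g_0,\dots,g_k$. For $S\subset\{0,\dots,k\}$, put $\chi_S(g)=(-1)^{\sum_{i\in S}g_i}$, and let $\mathbb C_S$ be the complex line with this character. Define
$$\mathcal S_0=\{\varnothing\},\qquad \mathcal S_j=\{S\subset\{1,\dots,j\}:j\in S\}\quad(1\le j\le k),$$
$$V_j=\bigoplus_{S\in\mathcal S_j}\mathbb C_{S\cup\{0\}}^{\oplus r},\qquad X=\prod_{j=0}^kS(V_j),\qquad W=\bigoplus_{\varnothing\ne S\subset\{1,\dots,k\}}\mathbb C_S^{\oplus(r+e)}.$$
Here $S(V_j)$ is the unit sphere of $V_j$.

**Proposition 5.** *If $r\ge2^k\big(e+7k^2\log(2r)\big)$, then every continuous $G$-equivariant map $X\to W$ has a zero.*

We apply this to nested antipodal configurations, which are also the basis of [K1]. Adding the lengths $|t_j(a)|$ to the test map below lets us work with an abelian group and only $k+1$ spheres.

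**Proof of Theorem 4.** Put $\ell=\log(N+1)$ and $x=N/(c+16\ell^3)$. We need a fibre with more than $x/2$ points, so we may assume $x\ge2$. Set
$$k=\lfloor\log x\rfloor,\qquad r=\lceil N/2\rceil,\qquad e=\lceil(c+k+1)/2\rceil.$$
Then $k\le\ell$, $\log(2r)\le\ell$ and $e\le c/2+\ell^3$. Hence
$$2^k\big(e+7k^2\log(2r)\big)\le x(c/2+8\ell^3)=N/2\le r,$$
and Proposition 5 applies. Regard $\mathbb C^r$ as a real subspace of $\mathbb R^{N+1}$.

Let $A=\{g\in G:g_0=0\}$. A point $t\in X$ has components $t_S\in\mathbb C^r$, indexed by $S\subset\{1,\dots,k\}$. For $a\in A$, put
$$t_j(a)=\sum_{S\in\mathcal S_j}\chi_S(a)t_S,\qquad w(a)=\sum_{j=0}^k10^{-j}t_j(a).$$
The mean of $|t_j(a)|^2$ over $A$ is $1$, and $|t_j(a)|\le2^{j/2}$. So every $w(a)$ lies within $1/2$ of the unit vector $t_\varnothing$. Define
$$\Psi_t(a)=\big(f([w(a)]),\ |w(a)|,\ |t_1(a)|,\dots,|t_k(a)|\big)\in\mathbb R^{N+c+k+1}\subset\mathbb C^{r+e}.$$

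An element $g=(g_0,g')$, with $g'\in A$, replaces $t_j(a)$ by $(-1)^{g_0}t_j(a+g')$. Thus $\Psi_{gt}(a)=\Psi_t(a+g')$. The Fourier coefficients $\sum_a\chi_S(a)\Psi_t(a)$, for $\varnothing\ne S\subset\{1,\dots,k\}$, therefore define an equivariant map $X\to W$. At a zero of this map, $\Psi_t$ is constant. In particular, $|t_j(a)|=1$ for all $j$ and $a$.

Suppose $a,b\in A$ first differ in coordinate $j$. Then $t_i(a)=t_i(b)$ for $i<j$, and $t_j(a)=-t_j(b)$. Hence
$$|w(a)-w(b)|\ge2\cdot10^{-j}-2\sum_{i>j}10^{-i}>0.$$
The $2^k$ vectors $w(a)$ are distinct, have equal length, and include no opposite pair. They give $2^k>x/2$ distinct points of $\mathbb RP^N$ with the same image. ∎

## 3. Proof of Proposition 5

We show that the Euler class of $W$ is nonzero in Morava $E$-theory of height $k+1$. For $k=1$, this is a version of the method used by Astey [A] and Davis [Da] to prove nonimmersion theorems.

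We use the following standard facts [LT, GH]. There is an even periodic $E_\infty$ ring spectrum $E$ with $\pi_0E=\mathbb Z_2[[u_1,\dots,u_k]]$. Write $+_F$ for its formal group law, and put $u_0=2$ and $u_{k+1}=1$. Then
$$[2](t):=t+_Ft\equiv(\text{unit})\,u_jt^{2^j}\pmod{u_0,\dots,u_{j-1},t^{2^j+1}}\qquad(0\le j\le k+1).\tag{1}$$

Embed $G$ as $\{\pm1\}^{k+1}$ in $\mathbb T=(S^1)^{k+1}$, and extend $\chi_S$ to $\mathbb T$ as a product of coordinates. The function spectrum $R=E^{B\mathbb T_+}$ is an even periodic $E_\infty$ ring, and
$$\pi_0R=\pi_0E[[y_0,\dots,y_k]].$$
The Euler class of $\mathbb C_S$ is the formal sum $y_S$ of the $y_i$ with $i\in S$. Put
$$z_j=\prod_{S\in\mathcal S_j}y_{S\cup\{0\}}\quad(0\le j\le k),\qquad q_j=\prod_{S\in\mathcal S_j}y_S\quad(1\le j\le k).$$
The Euler class of $V_j$ is $z_j^r$, and that of $W$ is $(q_1\cdots q_k)^{r+e}$.

### 3.1. A regular quotient ring

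The ring in the next lemma is Drinfeld's ring of level structures [Dr, §4]. We include its construction. The symbol $\sim$ means equality up to a unit.

**Lemma 6.** *There is a regular sequence $\phi_0,\dots,\phi_k$ in $\pi_0R$ whose quotient $D$ is a regular local ring with the following properties.*

*(a) $[2](y_j)=0$ for all $j$.*

*(b) $z_0,\dots,z_k$ is a regular sequence.*

*(c) $q_j\sim z_j-z_0\cdots z_{j-1}$ for $1\le j\le k$.*

*(d) $2\sim z_0\cdots z_k\,q_1\cdots q_k$.*

**Proof.** Start with $D_{-1}=\pi_0E$. We construct complete regular local rings $D_j$ with regular parameters $y_0,\dots,y_j,u_{j+1},\dots,u_k$, such that $[2](y_i)=0$ for $i\le j$ and
$$D_j/(y_0,\dots,y_j)=\pi_0E/(u_0,\dots,u_j).$$

In the domain $D_{j-1}$, the $2^j$ elements $y_S$ with $S\subset\{0,\dots,j-1\}$ are roots of $[2](t)$. They are distinct because their linear terms are distinct. So
$$[2](t)=\phi_j(t)\prod_{S\subset\{0,\dots,j-1\}}(t-y_S)\tag{2}$$
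for a power series $\phi_j$. By (1), $\phi_j(y_j)$ is congruent to a unit times $u_j$ modulo $(y_0,\dots,y_j)$. It can therefore replace $u_j$ in the regular system of parameters of $D_{j-1}[[y_j]]$. Hence $D_j=D_{j-1}[[y_j]]/(\phi_j(y_j))$ has the required properties.

Put $D=D_k$. Lifts of the elements $\phi_j(y_j)$ to $\pi_0R$ form a regular sequence with quotient $D$, and (a) holds. Factorization (2) is also valid for $j=k+1$, where $\phi_{k+1}$ is a unit. Comparing coefficients of $t$ gives $2\sim\prod_{S\neq\varnothing}y_S$, which is (d).

A prime ideal containing every $z_j$ contains, for each $j$, some $y_S$ with $\max S=j$. By induction it contains every $y_j$. Thus $z_0,\dots,z_k$ is a system of parameters of the regular local ring $D$, which gives (b).

For (c), recall that the ordinary difference and the formal difference of two elements agree up to a unit. By (a), it follows that $y_S-y_{S'}\sim y_{S\triangle S'}$. Consider
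$$P(t)=\prod_{S\subset\{1,\dots,j-1\}}(t+_Fy_S).$$
It takes the value $z_0\cdots z_{j-1}$ at each of the $2^{j-1}$ distinct points $y_{S\cup\{0\}}$ with $S\subset\{1,\dots,j-1\}$. It reduces to $t^{2^{j-1}}$ modulo the maximal ideal of $D$. Hence, in $D[[t]]$,
$$P(t)-z_0\cdots z_{j-1}\sim\prod_{S\subset\{1,\dots,j-1\}}(t-y_{S\cup\{0\}}).$$
Substituting $t=y_{\{0,j\}}$ gives (c). ∎

### 3.2. From topology to ideal membership

**Lemma 7.** *If some equivariant map $X\to W$ has no zero, then $(q_1\cdots q_k)^{r+e}\in(z_0^r,\dots,z_k^r)$ in $D$.*

**Proof.** We work in the homotopy category of $R$-modules [EKMM], which is $\pi_0R$-linear. Write $b_1,\dots,b_m$ for the regular sequence $\phi_0,\dots,\phi_k,z_0^r,\dots,z_k^r$ in $\pi_0R$, and let $J$ be the ideal it generates. Let $R/b$ denote the cofibre of multiplication by $b$, and put
$$M=R/b_1\wedge_R\cdots\wedge_RR/b_m.$$
By regularity, the canonical map $R\to M$ induces the quotient map $\pi_0R\to\pi_0R/J=\pi_0M$.

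Multiplication by $b_i$ on $R/b_i$ vanishes on $R$, so it factors through a map $\Sigma R\to R/b_i$. Since $\pi_0R$ is a domain and $\pi_{\rm odd}R=0$, we have $\pi_1(R/b_i)=0$. Thus $b_i$ acts as zero on $R/b_i$, and every element of $J$ acts as zero on $M$. Consequently, if $b\in J$, every $R$-module map $M'\to M$ extends over the cofibre $M'/b$.

The space
$$Y=E\mathbb T\times_GX=E\mathbb T\times_{\mathbb T}(X\times\mathbb T/G)$$
is an iterated sphere bundle over $B\mathbb T$. The bundles are those of $V_0,\dots,V_k$ and of the squares of the coordinate characters. Their Euler classes are $z_j^r$ and $[2](y_j)$, which all lie in $J$.

By the Thom isomorphism, passing to the sphere bundle of a complex vector bundle replaces the $R$-module of $E$-cochains by the cofibre of multiplication by the Euler class. So $R\to M$ factors through $R\to E^{Y_+}$. The kernel of $\pi_0R\to E^0(Y)$ is therefore contained in $J$.

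An equivariant map without zeros is a nowhere vanishing section of the bundle $W$ over $Y$. The Euler class of $W$ then lies in this kernel. ∎

### 3.3. The algebraic obstruction

By Lemmas 6 and 7, the next lemma completes the proof of Proposition 5.

**Lemma 8.** *Let $z_0,\dots,z_k$ be a regular sequence in a Noetherian local ring $D$. Put*
$$Q_j=z_j-z_0\cdots z_{j-1},\qquad \Pi=z_0\cdots z_k\,Q_1\cdots Q_k,$$
*and assume $2\sim\Pi$. If $r\ge2^k(e+7k^2\Lambda)$, where $\Lambda=\log(2r)$, then*
$$(Q_1\cdots Q_k)^{r+e}\notin(z_0^r,\dots,z_k^r).$$

**Proof.** For an exponent vector $a$, let $I_a=(z_0^{a_0+1},\dots,z_k^{a_k+1})$. Then $z^a\notin I_a$. Indeed, positive powers of the $z_j$ form a regular sequence in any order, so otherwise we could cancel the factors $z_j^{a_j}$ one at a time and obtain $1\in(z_0,\dots,z_k)$.

It therefore suffices to find integers $r_j\ge r+e$, and a vector $a$ with all $a_j<r$, such that
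$$\prod_{j=1}^kQ_j^{r_j}\equiv(\text{unit})\,z^a\pmod{I_a}.\tag{3}$$

*The expansion.* Let $B$ be a power of two with $2k\Lambda<B\le4k\Lambda$, and put $B_j=2^{k-j}B$. Let $r_j$ be the least multiple of $B_j$ that is at least $r+e$. The hypothesis gives $r_j\le2r$. Expand
$$\prod_jQ_j^{r_j}=\sum_{i=(i_1,\dots,i_k)}\pm\Big(\prod_j\binom{r_j}{i_j}\Big)z^{m(i)}.$$
With $\sigma_j(i)=\sum_{l>j}i_l$, the exponents are
$$m_0=\sigma_0,\qquad m_j=r_j-i_j+\sigma_j=r_j+2\sigma_j-\sigma_{j-1}\quad(j\ge1).$$
Let $v(i)$ be the 2-adic valuation of the coefficient. Odd integers are units of $D$, so the term indexed by $i$ is a unit times $\Pi^{v(i)}z^{m(i)}$.

Grade integer polynomials in the $z_j$ by $\deg z_0=1$ and $\deg z_j=2^{j-1}$ for $j\ge1$. Then $Q_j$ and $\Pi$ are homogeneous, and all the monomials $z^{m(i)}$ have the same degree.

*The distinguished term.* Successively for $j=k,\dots,1$, let $i_j^*$ be the least multiple of $B_j$ with
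$$i_j^*\ge\sigma_j(i^*)+e+2B_j.$$
Then $m_j(i^*)<r-B_j$ for $j\ge1$. Also $\sigma_{j-1}(i^*)<2\sigma_j(i^*)+e+3B_j$, so
$$m_0(i^*)<2^ke+3k2^{k-1}B\le2^k(e+6k^2\Lambda).$$
In particular $i_j^*<r\le r_j$, so $i^*$ occurs in the expansion. Put $v=v(i^*)$. Kummer's theorem gives $v\le\sum_j\log r_j\le k\Lambda<B/2$. Define $a$ by
$$z^a=z^{m(i^*)}(z_0z_1^2\cdots z_k^2)^v.$$
The estimates above give $a_j<r$ for all $j$.

Every monomial other than $z^a$ of degree at least $\deg z^a$ lies in $I_a$. The homogeneous polynomial $\Pi^vz^{m(i^*)}$ contains $z^a$ with coefficient $1$, as its lexicographically leading monomial for $z_k>\dots>z_0$. So the term indexed by $i^*$ is congruent to a unit times $z^a$. Every term with $v(i)>v$ lies in $I_a$, because $\Pi^{v(i)}z^{m(i)}$ has degree greater than $\deg z^a$.

*The other terms.* Let $i\ne i^*$. Its term lies in $I_a$ unless $m_j(i)\le a_j$ for all $j$. Assume these inequalities. We show that $v(i)>v$.

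Put $\gamma_j=2v-\sigma_j(i)+\sigma_j(i^*)$. The inequalities give
$$\gamma_0\ge0,\qquad\gamma_{j-1}\le2\gamma_j,\qquad\gamma_k=2v.$$
Hence $0\le\gamma_j\le2^{k-j}\cdot2v<B_j$, and
$$|i_j-i_j^*|=|\gamma_j-\gamma_{j-1}|\le\gamma_j<B_j.$$

Write $\nu$ for the 2-adic valuation. Both $r_j$ and $i_j^*$ are multiples of the power of two $B_j$. If $i_j=i_j^*+t$ with $0<t<B_j$, then
$$\binom{r_j}{i_j}\Big/\binom{r_j}{i_j^*}=\frac{r_j-i_j^*}{i_j^*+t}\prod_{s=1}^{t-1}\frac{r_j-i_j^*-s}{i_j^*+s}$$
has valuation $\nu(r_j-i_j^*)-\nu(t)>0$. The case $i_j<i_j^*$ follows from the symmetry of binomial coefficients. Thus $v(i)>v$, which proves (3). ∎

This completes the proofs of Proposition 5 and of Theorems 4 and 2.

## 4. Seven cuts: proof of Theorem 3

Put $d=n-1$. For $p\in\operatorname{int}K$, define an odd function on $S^d$ by
$$F_p(u)=\operatorname{vol}\{x\in K:\langle x-p,u\rangle\ge0\}-\tfrac12\operatorname{vol}K.$$
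By [PTW], or [WXY, Lemma 2.1], it is $C^1$ and
$$\nabla F_p(u)=\operatorname{vol}_d(K\cap H)\,\big(c(K\cap H)-p\big),\qquad H=p+u^\perp.\tag{4}$$
So $\mathcal B_K(p)$ corresponds to the antipodal pairs of critical points of $F_p$.

For the rest of this section, $d\ge4$. We may assume that every $F_p$ has finitely many critical points. As in Pardon's work on concurrent normals [P], we study the whole family of functions at once.

### 4.1. Morse-theoretic preliminaries

Let $\Sigma$ be the $n$-manifold of oriented hyperplanes meeting $\operatorname{int}K$, and define $g:\Sigma\to\mathbb R^n$ by $g(H)=c(K\cap H)$. The radial function of $K-p$ is locally Lipschitz jointly in $p$ and the direction. Using polar coordinates in $H$, we see that $g$ and the section volume are locally Lipschitz. Thus $\nabla F_p$ is Lipschitz, and $p\mapsto F_p$ is continuous in $C^1$.

Call $p$ *regular* if $g$ has an invertible differential at every point of $g^{-1}(p)$. By Rademacher's theorem and the area formula, almost every $p$ is regular. For such $p$, formula (4) shows that $\nabla F_p$ has an invertible differential, the Hessian, at each critical point.

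Let $f$ be a function on $S^d$ with Lipschitz gradient and finitely many critical points. For a critical point $x$, put
$$c_j(f,x)=\dim H_j\big(\{f<f(x)\}\cup\{x\},\ \{f<f(x)\};\mathbb Q\big),\qquad m_j(f)=\sum_xc_j(f,x).$$
These are the ranks of the critical groups, or equivalently the Betti numbers of the Conley index of $x$ for the downward gradient flow. We use the following standard facts [Ch, Ch. I; Co].

- **(M1)** $c_0(f,x)$ is $1$ if $x$ is a local minimum, and $0$ otherwise. If $x$ has a nondegenerate Hessian of index $i$, then $c_j(f,x)=\delta_{ij}$. Differentiability of the gradient at $x$ suffices for this, since $x$ stays uniformly isolated during the linear homotopy to the quadratic Taylor polynomial.
- **(M2)** $\sum_jm_j(f)\tau^j=1+\tau^d+(1+\tau)\sum_jb_j\tau^j$, with all $b_j\ge0$.
- **(M3)** Let $U$ be a small ball about $x$. If $\tilde f$ is of the same class and sufficiently $C^1$-close to $f$, then
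$$\sum_{\tilde x\in U}\sum_jc_j(\tilde f,\tilde x)\tau^j=\sum_jc_j(f,x)\tau^j+(1+\tau)Q(\tau),$$
where $Q$ has nonnegative coefficients.

Write $m_j(p)=m_j(F_p)$. For regular $p$, oddness gives $m_j=m_{d-j}$, and hence $b_j=b_{d-1-j}$. Since $d\ge4$,
$$|\mathcal B_K(p)|=1+\sum_jb_j\ge1+2(b_0+b_1)=1+2m_1(p).$$
It suffices to find a regular $p$ with $m_1(p)\ge3$. Suppose there is none. By (M3) and (M2),
$$m_0(p)-1\le m_1(p)\le2\qquad\text{for every }p\in\operatorname{int}K.\tag{5}$$
We use (5) to construct a family of zero-cycles on $S^d$ that cannot exist.

### 4.2. Passes

Suppose $f=F_p$ has exactly two local minima $a$ and $b$. Let $t$ be the least level such that they lie in one component of $\{f\le t\}$. The minima are strict, so $t>f(a),f(b)$.

Every component of an open sublevel set contains a local minimum. So $\{f<t\}$ has exactly two components, $U_a\ni a$ and $U_b\ni b$. As there is no local minimum at level $t$, we have $\{f\le t\}=\overline U_a\cup\overline U_b$. Hence $\overline U_a\cap\overline U_b$ is nonempty. We call its points *passes*.

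**Lemma 9.** *Every pass $s$ is a critical point with $c_1(f,s)\ge1$. There are at most two passes, and they are not antipodal.*

**Proof.** Near a noncritical point of level $t$, the set $\{f<t\}$ is connected. So $s$ is critical.

Choose a closed ball about $s$ containing no other critical point, and a sequence in $U_a$ tending to $s$. The downward gradient lines from these points leave the ball after times tending to infinity. A limit of their exit points has its backward orbit in the ball, so this orbit converges to $s$. The limit point therefore lies in $\overline U_a\cap\{f<t\}=U_a$.

Thus a gradient line descends from $s$ into $U_a$, and likewise one descends into $U_b$. Together they form a relative 1-cycle whose boundary in $H_0(\{f<t\})$ is nonzero. This proves $c_1(f,s)\ge1$. By (5), there are at most two passes.

Suppose $s$ and $-s$ are both passes. By (M3) and (5), for every $p'$ near $p$ there is exactly one critical point $\sigma(p')$ near $s$ with $c_1\ne0$, and exactly one such point $\sigma'(p')$ near $-s$. By (M3), both depend continuously on $p'$.

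The hyperplanes through $p'$ with normals $\sigma(p')$ and $-\sigma'(p')$ define two continuous local sections of $g$ that agree at $p$. By invariance of domain, the first has open image in $\Sigma$. Hence the two sections agree near $p$. But at a regular $p'$, the point $\sigma(p')$ has index $1$, while $-\sigma'(p')$ has index $d-1\neq1$. This is a contradiction. ∎

Let $I(p)$ be the single pass, or the shorter great-circle arc joining the two passes.

### 4.3. A family of zero-cycles

Let $\mathbb Z[S^d]$ be the free abelian topological group on $S^d$. Its cycles of the form $[x_1]+[x_2]+[x_3]-[x_4]-[x_5]$ make up a compact metrizable subspace $C$. Put
$$\zeta(p)=\sum_x\big(c_0(F_p,x)-c_1(F_p,x)\big)[x].$$
Denoting local minima by $a$ and $b$, define $\mathcal Z(p)\subset C$ by
$$\mathcal Z(p)=\begin{cases}\{[a]\},&m_0(p)=1,\\ \{[a]+[b]-[s]:s\in I(p)\},&m_0(p)=2,\\ \{\zeta(p)\},&m_0(p)=3.\end{cases}$$
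Each $\mathcal Z(p)$ is a point or an arc. By Lemma 9, $\mathcal Z(p)=\{\zeta(p)\}$ whenever $m_1(p)=m_0(p)-1$.

**Lemma 10.** *The set-valued map $\mathcal Z$ has closed graph.*

**Proof.** Let $p_i\to p$, and write $f_i=F_{p_i}$ and $f=F_p$. We may assume that $m_0(p_i)$ is constant. By (M3), it is at least $m_0(p)$.

*Case $m_0(p_i)=1$.* The minimum point of $f_i$ converges to that of $f$.

*Case $m_0(p_i)=3$.* Here $m_1(p_i)=2$. By (M3), for each critical point $x$ of $f$, the sum of $c_1-c_0$ over the nearby critical points of $f_i$ is at least $c_1(f,x)-c_0(f,x)$. Summing over $x$ gives $-1\ge m_1(p)-m_0(p)$. By (5), all these inequalities are equalities. Hence $\zeta(p_i)\to\zeta(p)$ and $\mathcal Z(p)=\{\zeta(p)\}$.

*Case $m_0(p_i)=2$.* Let $a_i,b_i,t_i,U_{a_i},U_{b_i}$ be as in §4.2. We use the following consequence of $C^1$-convergence.

> (D) Let $\rho>0$, and let $Y$ be a compact set containing no critical point of $f$. There is $\eta>0$ such that, for large $i$, every point of $Y$ starts a path of length at most $\rho$ along which $f_i$ decreases monotonically by at least $\eta$.

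Suppose first that $f$ has one local minimum $a$. Label the minima so that $f_i(a_i)\le f_i(b_i)$. Then $a_i\to a$. We claim that $\operatorname{diam}U_{b_i}\to0$.

Otherwise, along a subsequence, the connected sets $U_{b_i}$ contain points a fixed distance from the finite critical set of $f$. By (D), $f_i(b_i)\le t_i-\eta$. For large $i$, the connected set $\{f<t_i-\eta/2\}$ then contains $a_i$ and $b_i$ and lies in $\{f_i<t_i\}$, which is impossible. So the claim holds, and all cycles in $\mathcal Z(p_i)$ converge to $[a]$.

Now suppose that $f$ has two local minima $a,b$, with pass level $t$. After relabelling, $a_i\to a$, $b_i\to b$ and $t_i\to t$. Let passes $s_i$ of $f_i$ converge to $s$, so that $f(s)=t$.

For small $\rho$ and large $i$, the connected set $U_{a_i}$ meets the sphere of radius $\rho$ about $s$. By (D), it contains a point $y_i$ within $2\rho$ of $s$ with $f_i(y_i)<t_i-\eta$. The component of $y_i$ in $\{f_i<t_i-\eta\}$ contains a local minimum, which must be $a_i$. For large $i$ this component lies in $\{f<t\}$, so $y_i\in U_a$.

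Hence $s\in\overline U_a$, and likewise $s\in\overline U_b$. Limits of passes are therefore passes. Since the passes of $f$ are not antipodal, every limit of points of $I(p_i)$ lies in $I(p)$. ∎

### 4.4. The contradiction

Translate so that $0\in\operatorname{int}K$. Choose $\theta\in(2^{-1/n},1)$, and put $K'=\frac{d+\theta}{n}K$.

Let $p\in\partial K'$, $H\in\mathcal B_K(p)$ and $y\in K\cap H$. The Minkowski–Radon inequality for the centroid of the $d$-dimensional body $K\cap H$ gives $p=\frac dnx+\frac1ny$ with $x\in K$. So $y\notin\operatorname{int}(\theta K)$. Thus $H$ misses $\operatorname{int}(\theta K)$, which has more than half the volume of $K$.

It follows that every critical point $u$ of $F_p$ satisfies $\langle p,u\rangle F_p(u)<0$. Two passes have the same value, so they lie on the same side of the equator $p^\perp$. By compactness, the supports of all cycles in $\mathcal Z(p)$, for $p\in\partial K'$, stay a uniform distance from this equator.

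Let $\Gamma$ and $\Gamma_\partial$ be the graphs of $\mathcal Z$ over $K'$ and $\partial K'$. They are compact, and their projections have acyclic fibres. By the Vietoris–Begle theorem, these projections induce isomorphisms in Čech cohomology. In particular, $\check H^d(\Gamma;\mathbb Z)=0$, $\check H^d(\Gamma_\partial;\mathbb Z)\cong\mathbb Z$, and $\Gamma_\partial$ is connected.

By the Dold–Thom theorem [DT], there is a class $\omega\in H^d(\mathbb Z[S^d];\mathbb Z)$ whose pullback under any map $S^d\ni u\mapsto\sum n_i[h_i(u)]$ is $\sum n_i\deg h_i$ times the generator. The pullback of $\omega$ to $\Gamma$ is zero, so its pullback to $\Gamma_\partial$ is zero.

On $\Gamma_\partial$, however, we can slide the points of each cycle along meridians to the nearer of the poles $\pm p/|p|$. This deforms the map $(p,z)\mapsto z$ to
$$(p,z)\longmapsto\alpha\big[p/|p|\big]+(1-\alpha)\big[-p/|p|\big].$$
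The integer $\alpha$ is constant because $\Gamma_\partial$ is connected. The pullback of $\omega$ is therefore $\alpha\pm(1-\alpha)$ times a generator. This number is odd, a contradiction. Theorem 3 follows. ∎

## 5. Prescribing the cuts at the centroid: proof of Theorem 1

Now $d=n-1\ge2$. Write $\mathcal H=\{u_1^\perp,\dots,u_m^\perp\}$, with $u_i\in S^d$ and $m=|\mathcal H|$. The hemispherical transform
$$T\varphi(u)=\int_{\{v\in S^d:\langle u,v\rangle\ge0\}}\varphi(v)\,dv$$
is self-adjoint, and it is a bijection on smooth odd functions ([Ru]; [WXY, Lemma 3.1]).

For a smooth odd function $\varphi$ and small $\varepsilon>0$, define $K_{\varepsilon,\varphi}$ by its radial function $\rho$:
$$\rho^n=\rho_L^n+n\varepsilon\,T^{-1}\varphi.$$
This is a smooth, positively curved body tending to $L$ as $\varepsilon\to0$. For the ball, this perturbation is used in [JZ]. Since $\rho_L$ is even, the function $F_0$ of this body is exactly $\varepsilon\varphi$. Moreover,
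$$\int_{K_{\varepsilon,\varphi}}x\,dx=\frac1{n+1}\int_{S^d}u\,\rho^{n+1}=\varepsilon\int_{S^d}\varphi\psi+O(\varepsilon^2),\qquad \psi:=T^{-1}(u\rho_L).\tag{6}$$
The $n$ components of $\psi$ are smooth, odd and linearly independent.

We construct a family of odd functions with critical set $\{\pm u_i\}$ for which (6) has a stable zero.

**Step 1: a function with $m$ pairs of critical points.** Start with a nonzero linear function on $S^d$. As in [JZ], we insert degenerate critical points.

In a small chart where the function is $x_1+\text{const}$, subtract $\sigma(x_1)\beta(x_2,\dots,x_d)$. Here $\sigma$ and $\beta$ are smooth with small compact supports, $\sigma'\le1$ and $0\le\beta\le1$, and each of $\sigma'$ and $\beta$ equals $1$ exactly at the origin. This creates exactly one critical point. Do this in $m-1$ disjoint charts in the positive hemisphere, and extend oddly.

The resulting function $f$ has exactly $m$ antipodal pairs of critical points. Near a point of the equator, choose an open set $U$, disjoint from $-U$, with coordinates $(f,x_2,\dots,x_d)$ ranging over $(-\delta,\delta)^d$.

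**Step 2: a function with zero moment.** Choose a nonzero odd polynomial function $h$ on $S^d$ with $\int h\psi=0$ and $|h|<\delta$. This is possible because there are only $n$ linear conditions. The critical set of $h$ has measure zero.

By Vitali's covering theorem, almost all of an open hemisphere is covered by disjoint closed discs $\Delta_1,\Delta_2,\dots$ contained in it. We may require that each disc avoids the points $\pm u_i$ and lies in a chart whose first coordinate is $h$.

No nontrivial linear combination of the components of $\psi$ vanishes on all these discs. So there are smooth odd functions $\beta_1,\dots,\beta_n$, supported in the interiors of finitely many of the discs $\pm\Delta_i$, such that $\int\beta_l\psi$ is the $l$-th standard basis vector. Choose $\eta>0$ so that $h+\sum\lambda_l\beta_l$ has no critical point in these discs whenever $|\lambda|\le\eta$.

Then choose $M$ so large that $Y=\bigcup_{i\le M}(\Delta_i\cup-\Delta_i)$ contains these discs and
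$$(\|f\|_\infty+\delta)\int_{S^d\setminus Y}|\psi|<\eta/2.\tag{7}$$

**Step 3: combining the two functions.** For $i\le M$, use coordinates $(h,y_2,\dots,y_d)$ near $\Delta_i$ to embed this disc in $U$ by
$$(h,y_2,\dots,y_d)\longmapsto(h,\ a_i\pm\tau y_2,\ \tau y_3,\dots,\tau y_d).$$
Take the numbers $a_i\in(-\delta,\delta)$ distinct, take $\tau>0$ small, and choose each sign so that the embedding preserves orientation. The images are then disjoint.

There is an odd diffeomorphism $\Phi$ of $S^d$ that extends these embeddings and maps $\{\pm u_i\}$ onto the critical set of $f$. To see this, shrink the discs, and move the discs and marked points one at a time along paths avoiding the others and their antipodes. This is possible because $d\ge2$. The disc theorem and the isotopy extension theorem [Hi, Ch. 8], applied in $\mathbb RP^d$, give an ambient isotopy whose lift ends at $\Phi$.

We now have $f\circ\Phi=h$ on $Y$. For $|\lambda|\le\eta$, put
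$$\varphi_\lambda=f\circ\Phi+\sum_l\lambda_l\beta_l.$$
Its critical set is exactly $\{\pm u_1,\dots,\pm u_m\}$. By (7), $\big|\int\varphi_\lambda\psi-\lambda\big|<\eta/2$.

The error in (6) is uniform in $\lambda$. So, for every sufficiently small $\varepsilon>0$, the continuous map
$$\lambda\longmapsto\varepsilon^{-1}\int_{K_{\varepsilon,\varphi_\lambda}}x\,dx$$
differs from the identity by less than $\eta$ on the ball $|\lambda|\le\eta$. By Brouwer's theorem it has a zero. The corresponding body has centroid $0$, and (4) gives $\mathcal B_K(0)=\mathcal H$. These bodies converge to $L$ in $C^\infty$ as $\varepsilon\to0$. ∎

## References

[A] L. Astey, Geometric dimension of bundles over real projective spaces, *Quart. J. Math. Oxford* 31 (1980).

[BK] P. Blagojević, R. Karasev, Local multiplicity of continuous maps between manifolds, arXiv:1603.06723.

[Ch] K.-C. Chang, *Infinite Dimensional Morse Theory and Multiple Solution Problems*, Birkhäuser, 1993.

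[Co] C. Conley, *Isolated Invariant Sets and the Morse Index*, AMS, 1978.

[Da] D. M. Davis, A strong nonimmersion theorem for real projective spaces, *Ann. of Math.* 120 (1984).

[DT] A. Dold, R. Thom, Quasifaserungen und unendliche symmetrische Produkte, *Ann. of Math.* 67 (1958).

[Dr] V. G. Drinfeld, Elliptic modules, *Math. USSR-Sb.* 23 (1974).

[EKMM] A. Elmendorf, I. Kriz, M. Mandell, J. P. May, *Rings, Modules, and Algebras in Stable Homotopy Theory*, AMS, 1997.

[GH] P. Goerss, M. Hopkins, Moduli spaces of commutative ring spectra, in *Structured Ring Spectra*, Cambridge Univ. Press, 2004.

[Gr] B. Grünbaum, On some properties of convex sets, *Colloq. Math.* 8 (1961).

[Hi] M. Hirsch, *Differential Topology*, Springer, 1976.

[JZ] X. Jiao, H. Zhu, Barycentric cuts at maximal depth and a five-cut theorem, arXiv:2608.01721.

[K1] R. Karasev, Multiplicity of continuous maps between manifolds, arXiv:1002.0660.

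[K2] R. Karasev, Geometric coincidence results from multiplicity of continuous maps, arXiv:1106.6176.

[LT] J. Lubin, J. Tate, Formal moduli for one-parameter formal Lie groups, *Bull. Soc. Math. France* 94 (1966).

[MTY] S. Myroshnychenko, K. Tatarko, V. Yaskin, Answers to questions of Grünbaum and Loewner, *Adv. Math.* (2025).

[P] J. Pardon, Concurrent normals to convex bodies and spaces of Morse functions, *Math. Ann.* 352 (2012).

[PTW] Z. Patáková, M. Tancer, U. Wagner, Barycentric cuts through a convex body, *Discrete Comput. Geom.* 68 (2022); arXiv:2003.13536.

[Ru] B. Rubin, Inversion and characterization of the hemispherical transform, *J. Anal. Math.* 77 (1999).

[WXY] S. Wang, G. Xiong, K. Yang, A complete solution to the Grünbaum–Loewner centroid problems, arXiv:2606.19865.
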